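\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\lieg}{\mathfrak g}
\newcommand{\liea}{\mathfrak a}
\newcommand{\lieq}{\mathfrak q}
\newcommand{\liek}{\mathfrak k}
\newcommand{\liep}{\mathfrak p}
\newcommand{\sm}{\smallsetminus}
\newcommand{\inv}{^{-1}}

\title[Contact actions of higher-rank lattices]{Minimal dimension and global rigidity for actions of higher-rank lattices on contact manifolds}
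\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a lattice in a split simple Lie group $G$ of rank at least $2$. We determine the least dimension of a closed contact manifold on which $\Gamma$ acts by contactomorphisms with infinite image. It is the dimension $c(G)$ of the adjoint variety of $G$; for $\SL(n,\R)$ this is $2n-3$. In dimension $c(G)$, we show that every such action is smoothly conjugate, by a contactomorphism, to a lift of the standard action to a finite cover of the adjoint variety.
\end{abstract}
\maketitle

\section{Introduction and statement of results}

This paper concerns actions of higher-rank lattices that preserve a contact structure. A basic problem of the \emph{Zimmer program} \cite{ZimICM} is to find, for a given kind of geometric structure, the least dimension in which such a lattice can preserve the structure without acting through a finite group, and to identify the actions in that dimension. There are four classical families of diffeomorphism groups: all diffeomorphisms, and those preserving a volume form, a symplectic form, or a contact structure. The first three have received much attention; see \cite{BFH1,BFH2,ABZ,BRW3} and, for symplectic actions, \cite{Pol}. The problem has also been studied for K\"ahler manifolds \cite{CZ} and for conformal structures \cite{Pec}.

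We solve the problem in the contact case for all lattices, cocompact or not, in split simple groups. A contact structure is not rigid and does not determine a volume, and in fact the extremal actions preserve no probability measure. The only earlier lower bound we know in this setting is the theorem of Brown, Fisher and Hurtado \cite{BFH1,BFH2} for arbitrary smooth actions. For $\SL(n,\Z)$ it excludes dimensions below $n-1$. Theorem \ref{thm:finite} raises this to the optimal value $2n-3$, and Theorem \ref{thm:class} classifies the actions in that dimension.

If derivatives grow exponentially, then by \cite{BFH1,BFH2} the suspension of the action carries a measure that is invariant under a Cartan subgroup and has a nonzero Lyapunov exponent. By a theorem of Brown, Rodriguez Hertz and Wang \cite{BRW1}, each root group that fails to preserve this measure accounts for one exponent. The contact structure pairs the exponents with one another, and the root groups that do preserve the measure give them a Weyl symmetry. We show that these constraints are incompatible below the critical dimension. In the critical dimension they force the measure to be finitely supported on fibers, and we then show that its support is a smooth manifold. This last step follows the strategy of Katok--Spatzier \cite{KSp} and Kalinin--Katok \cite{KK}. Its closest predecessor is \cite{BRW3}, where measurable boundary maps are shown to be smooth and actions of lattices in $\SL(n,\R)$ on $(n-1)$-manifolds are classified. See \cite{RHW} for recent work on real-analytic actions in dimension $n$.

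\subsection{Standing assumptions and notation}
Throughout, $G$ is the group of real points of a simply connected, $\R$-split, simple algebraic group of rank $\ell\ge2$, and $\Gamma\subset G$ is a lattice. Since lattices lift to finite covers, this includes lattices in all connected linear groups locally isomorphic to $G$.

Write $\lieg=\liea\oplus\bigoplus_{\beta\in\Sigma}\lieg^\beta$ for a root space decomposition and put $A=\exp\liea$. We regard linear functionals on $\liea$ as functions on $A$. Each $\lieg^\beta$ is a line, and $U^\beta=\{u_\beta(s):s\in\R\}$ is the corresponding root group. A set $\Delta\subset\Sigma$ is \emph{closed} if it contains every root that is a sum of two of its elements. It is \emph{parabolic} if moreover $\Delta\cup-\Delta=\Sigma$.

We let $M$ be a closed connected manifold of dimension $d=2m+1$ with a $C^\infty$ contact structure $\xi\subset TM$, not necessarily co-orientable. A \emph{contact action} is a homomorphism $\alpha$ from $\Gamma$ to the group of $C^\infty$ diffeomorphisms of $M$ preserving $\xi$. We abbreviate $\alpha(\gamma)(x)$ to $\gamma x$.

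\subsection{The adjoint variety and two associated numbers}
Choose positive roots, let $\theta$ be the highest root, and let $Q_\theta$ be the normalizer of $\lieg^\theta$ in $G$. The flag manifold $G/Q_\theta$ is called the \emph{adjoint variety}. The hyperplane orthogonal to $\lieg^\theta$ for the Killing form defines a $G$-invariant contact structure on it (see \cite{Boo}), which we call \emph{standard}.

\begin{definition}
Let $c(G)=\dim G/Q_\theta$. Let $v(G)$ be the least codimension of a proper parabolic subgroup of $G$.
\end{definition}

Both numbers depend only on $\Sigma$, and we also write them as $c(\Sigma)$ and $v(\Sigma)$. Their values are as follows, with $\ell\ge3$ in type $B$ and $\ell\ge4$ in type $D$.
\[
\begin{array}{c|ccccccccc}
\Sigma&A_\ell&B_\ell&C_\ell&D_\ell&E_6&E_7&E_8&F_4&G_2\\ \hline
v&\ell&2\ell-1&2\ell-1&2\ell-2&16&27&57&15&5\\
c&2\ell-1&4\ell-5&2\ell-1&4\ell-7&21&33&57&15&5
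\end{array}
\]
In particular $c(G)$ is odd and $v(G)\le c(G)<2v(G)$. Every nonzero coadjoint orbit of $G$ has dimension at least $c(G)+1$, the dimension of the minimal nilpotent orbit (see \cite{CM}).

\begin{example}
For $G=\SL(n,\R)$, the adjoint variety is the projectivized cotangent bundle of $\R P^{n-1}$. For $G=\Sp(2n,\R)$, it is $\R P^{2n-1}$.
\end{example}

\subsection{Statement of results}

\subsubsection{Finiteness below the critical dimension}

\begin{theorem}\label{thm:finite}
If $\dim M<c(G)$, then every contact action of $\Gamma$ on $(M,\xi)$ has finite image.
\end{theorem}

The action on $G/Q_\theta$ shows that the bound is optimal for every $\Gamma$. In types $C_\ell$, $E_8$, $F_4$ and $G_2$ we have $c(G)=v(G)$, and Theorem \ref{thm:finite} is contained in \cite{BFH1,BFH2}. In all other types it improves on their bound.

\subsubsection{Classification in the critical dimension}

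\begin{theorem}\label{thm:class}
Suppose $\dim M=c(G)$, and let $\alpha$ be a contact action of $\Gamma$ on $(M,\xi)$ with infinite image. Then there is a $\Gamma$-equivariant, finite, $C^\infty$ covering map $M\to G/Q_\theta$ that pulls the standard contact structure back to $\xi$.
\end{theorem}

We record two special cases.

\begin{corollary}
Let $\Gamma\subset\SL(n,\R)$, $n\ge3$, be a lattice with an infinite contact action on $(M,\xi)$. Then $\dim M\ge2n-3$. If equality holds, then $(M,\xi)$ is an equivariant finite cover of the projectivized cotangent bundle of $\R P^{n-1}$.
\end{corollary}

\begin{corollary}
If $\Gamma$ has an infinite contact action on a closed contact $3$-manifold, then $G$ is $\SL(3,\R)$ or $\Sp(4,\R)$ and the manifold is covered by the standard contact sphere. In particular, all contact actions of $\Gamma$ on closed overtwisted $3$-manifolds have finite image.
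\end{corollary}

Our arguments count roots without multiplicity, and we do not determine the critical dimension for non-split groups.

\section{The suspension space and its Lyapunov exponents}

\subsection{The suspension space}\label{sec:susp}
Let $\Gamma$ act on $G\times M$ by $(g,x)\gamma=(g\gamma,\gamma\inv x)$ and let $X$ be the quotient. The group $G$ acts on $G\times M$ by left translation in the first coordinate, hence on $X$, and $X$ fibers over $G/\Gamma$ with fiber $M$. We identify objects on $X$ with their $\Gamma$-equivariant lifts to $G\times M$.

Fix a Riemannian metric on $M$. Fix also a Borel fundamental domain $\mathcal D\subset G$ that is precompact if $\Gamma$ is cocompact and lies in a Siegel fundamental set otherwise. For $g\in\mathcal D\gamma$ put $d_g(x,y)=d(\gamma x,\gamma y)$, and measure tangent vectors over $g$ in the same way. These metrics are $\Gamma$-equivariant, and they are uniformly comparable when $g$ ranges over a compact set.

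For $h\in G$ and $g\in\mathcal D$, define $\gamma(h,g)\in \Gamma$ by $hg\in\mathcal D\gamma(h,g)$. It follows from \cite{LMR} that for every compact $B\subset G$, the word length satisfies
\begin{equation}\label{eq:int}
\int_{\mathcal D}\ \sup_{h\in B}|\gamma(h,g)|\,dg<\infty;
\end{equation}
see \cite[Section 2]{BRW1}. Each $C^r$ norm of $\alpha(\gamma)$ is at most exponential in $|\gamma|$. Thus the logarithms of the fiberwise $C^r$ norms of the $G$-action are integrable for every measure on $X$ that projects to Haar measure.

\subsection{Two symmetries of the exponents}
By a \emph{Haar lift} we mean an $A$-invariant, $A$-ergodic probability measure $\mu$ on $X$ that projects to the Haar measure on $G/\Gamma$. By the higher-rank multiplicative ergodic theorem \cite{BRW2}, the derivative of $A$ along the fibers has $d$ Lyapunov exponents, counted with multiplicity, and these are linear functionals on $\liea$. We write $\lambda_0$ for the exponent of $TM/\xi$ and $\lambda_1,\dots,\lambda_{2m}$ for the exponents of $\xi$. Put
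\[
\Sigma_\mu=\{\beta\in\Sigma: \mu\text{ is $U^\beta$-invariant}\},\qquad \Psi_\mu=\Sigma\sm\Sigma_\mu .
\]
The stabilizer of $\mu$ is a closed subgroup of $G$, so $\Sigma_\mu$ is closed. Let $W_\mu$ be the group generated by the reflections in the roots of $\Sigma_\mu\cap-\Sigma_\mu$.

\begin{claim}\label{claim:sym}
The multiset $\{\lambda_1,\dots,\lambda_{2m}\}$ is invariant under $\lambda\mapsto\lambda_0-\lambda$ and under $W_\mu$. Moreover, $W_\mu$ fixes $\lambda_0$.
\end{claim}

\begin{proof}
The Lie bracket induces an invariant nondegenerate skew form $\xi\times\xi\to TM/\xi$. Hence $\xi\cong\xi^*\otimes(TM/\xi)$ equivariantly, which gives the first symmetry. If $\pm\beta\in\Sigma_\mu$, the reflection in $\beta$ is represented by an element of $\langle U^\beta,U^{-\beta}\rangle$. This element normalizes $A$ and preserves $\mu$ and $\xi$, which gives the remaining assertions.
\end{proof}

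\subsection{Results from the literature}
The following statement combines the two main steps of \cite{BFH1}, and of \cite{BFH2} for nonuniform lattices. Neither step involves a bound on the dimension. The first alternative holds when derivatives grow uniformly subexponentially, and rests on strong property (T) \cite{Laf,dLdlS,dlS}. In the second we have passed to an ergodic component, which still projects to Haar measure by Moore's ergodicity theorem.

\begin{theorem}[\cite{BFH1,BFH2}]\label{thm:BFH}
For any $C^\infty$ action of $\Gamma$ on a closed manifold, either there is an invariant $C^r$ Riemannian metric for every finite $r$, or there is a Haar lift with a nonzero Lyapunov exponent.
\end{theorem}

\begin{theorem}[{\cite[Proposition 5.1]{BRW1}}]\label{thm:nonres}
If $\mu$ is a Haar lift and $\psi\in\Psi_\mu$, then some Lyapunov exponent of $\mu$ is a positive multiple of $\psi$.
\end{theorem}

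Distinct roots are not positively proportional. Therefore
\begin{equation}\label{eq:count}
|\Psi_\mu|\le d.
\end{equation}

We also use Zimmer's cocycle superrigidity theorem \cite{ZimBook} in the following form.

\begin{theorem}[{\cite[Theorem 1.4]{FM}}]\label{thm:CSR}
Let $S$ be the group of real points of a simply connected, $\R$-split, simple algebraic group of rank at least $2$, acting ergodically by measure-preserving transformations of a probability space. Let $\mathcal A$ be a cocycle with values in a real linear algebraic group $L$, and suppose $\sup_{s\in B}\log\|\mathcal A(s,\cdot)\|$ is integrable for every compact $B\subset S$. Then $\mathcal A$ is cohomologous to the product of a continuous homomorphism $\pi\colon S\to L$ and a cocycle with values in a compact group centralizing $\pi(S)$.
\end{theorem}

\begin{claim}\label{claim:rep}
Let $\mu$ be a Haar lift and let $\Sigma'\subset\Sigma_\mu$ be a closed irreducible root subsystem of rank at least $2$. Let $S$ be the simply connected split group of type $\Sigma'$, and let $\liea'\subset\liea$ be the span of the coroots of $\Sigma'$. Then the restrictions of $\lambda_1,\dots,\lambda_{2m}$ to $\liea'$ are the weights of a representation $S\to\Sp(2m,\R)$.
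\end{claim}

\begin{proof}
The group $S$ acts on $X$ through $G$ and preserves $\mu$. In suitable bounded measurable frames of $\xi$, the derivative cocycle takes values in the conformal symplectic group. By \eqref{eq:int}, Theorem \ref{thm:CSR} applies to almost every $S$-ergodic component of $\mu$. On such a component the exponents of $\exp\liea'$ are the restrictions of the $\lambda_i$, and they are also the weights of $\pi$. Since $S$ is perfect, $\pi(S)\subset\Sp(2m,\R)$.
\end{proof}

\section{Main propositions and proofs of Theorems \ref{thm:finite} and \ref{thm:class}}

\subsection{Exponents in low dimensions}
Our first proposition is where the contact structure yields the dimension bound.

\begin{proposition}\label{prop:exp}
Consider a contact action with $d\le c(G)$, and a Haar lift $\mu$ with a nonzero exponent. Then $d=c(G)$ and the following hold.
\begin{enumerate}
\item $\Sigma_\mu$ is a proper parabolic set.
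\item No two of the $d$ exponents are proportional.
\item There is $a\in A$ at which all exponents and all roots in $\Psi_\mu$ are negative.
\end{enumerate}
Moreover, either $|\Psi_\mu|=d$, or $|\Psi_\mu|=d-1$ and $\lambda_0$ is not proportional to a root.
\end{proposition}

\subsection{Smoothness of contracting Haar lifts}
Let $\mu$ be a Haar lift satisfying (1)--(3), and let $Q$ be the parabolic subgroup with root set $\Sigma_\mu$. Then $Q=TQ^\circ$, where $T$ is the finite torsion subgroup of the centralizer of $A$. Each measure $t_*\mu$, $t\in T$, is a Haar lift with the same exponents and the same set $\Sigma_\mu$. Their average $\bar\mu$ is $Q$-invariant. For $\psi\in\Psi_\mu$ and $\bar\mu$-almost every $(g,x)$, let $E^\psi(g,x)\subset T_xM$ be the Oseledets line whose exponent is proportional to $\psi$.

\begin{proposition}\label{prop:smooth}
In this situation there is a compact $C^\infty$ submanifold $Z\subset(Q\backslash G)\times M$ with the following properties.
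\begin{enumerate}
\item[(a)] $Z$ is $\Gamma$-invariant, and the projection $Z\to Q\backslash G$ is a finite covering.
\item[(b)] For almost every $g\in G$ and every $x$ with $(Qg,x)\in Z$, write $Z$ near $(Qg,x)$ as the graph of a map $\sigma$. Then for every $\psi\in\Psi_\mu$, the vector $\frac{d}{ds}\big|_{s=0}\sigma(Qu_\psi(s)g)$ spans $E^\psi(g,x)$.
\end{enumerate}
\end{proposition}

\subsection{Proofs of Theorems \ref{thm:finite} and \ref{thm:class}}
Let $\alpha$ be a contact action with infinite image, and suppose $d\le c(G)$. We must show that $d=c(G)$ and construct the covering map.

Suppose first that $\alpha$ preserves a sufficiently smooth Riemannian metric. The closure $K$ of $\alpha(\Gamma)$ is then a compact Lie group of positive dimension preserving $\xi$. By Margulis's superrigidity theorem \cite[Chapter VII]{Mar}, its Lie algebra $\liek$ is a sum of copies of the compact form of $\lieg\otimes\C$. A contact vector field everywhere tangent to $\xi$ is zero, so for some $x$ the evaluation map $\liek\to T_xM/\xi_x$ is nonzero. The stabilizer of $x$ is compact, so its identity component acts trivially on the line $T_xM/\xi_x$ and therefore fixes a nonzero element of $\liek^*$. Nonzero coadjoint orbits of $K^\circ$ are complex flag manifolds, of real dimension at least $2v(G)$. Thus $d\ge\dim Kx\ge2v(G)>c(G)$, a contradiction.

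By Theorem \ref{thm:BFH} there is consequently a Haar lift $\mu$ with a nonzero exponent. Proposition \ref{prop:exp} gives $d=c(G)$, which proves Theorem \ref{thm:finite}.

Let $Z$ be given by Proposition \ref{prop:smooth} and let $q\colon Z\to M$ be the projection. At almost every point of $Z$, the image of $Dq$ is $\bigoplus_{\psi\in\Psi_\mu}E^\psi$. If $|\Psi_\mu|=d-1$, this sum is $\xi$. By continuity $q$ is then everywhere tangent to $\xi$, and it has rank $d-1$ on an open set. This is impossible, because a contact structure in dimension $d\ge3$ has no integral hypersurface. Hence $|\Psi_\mu|=d=\dim Z$.

The action of $\Gamma$ on $Q\backslash G$ is minimal and proximal (see \cite{Mos,Mar}). The critical set of $q$ projects to a closed, invariant, null subset of $Q\backslash G$, so it is empty. Thus $q$ is a local diffeomorphism, and it is onto since $M$ is connected. Suppose $(y,x)$ and $(y',x)$ are distinct points of $Z$. Choose $\gamma_j$ such that the distance from $y\gamma_j$ to $y'\gamma_j$ tends to zero. Then $(y,x)\gamma_j$ and $(y',x)\gamma_j$ are distinct, have the same image under $q$, and converge to a common point along a subsequence. This contradicts local injectivity. So $q$ is a diffeomorphism. Identifying $Q\backslash G$ with $G/Q$ by inversion, we obtain an equivariant finite covering $M\to G/Q$.

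It remains to identify $Q$ and $\xi$. Let $\psi_0\in\Psi_\mu$ be the root proportional to $\lambda_0$, and put $\liep=\liea\oplus\bigoplus_{\beta\ne\psi_0}\lieg^\beta$. For $(Qg,x)\in Z$, consider the isomorphism
\[
\lieg/\lieq\to T_xM,\qquad Y\mapsto\tfrac{d}{ds}\big|_{s=0}\,\sigma(Q\exp(sY)g).
\]
By Proposition \ref{prop:smooth}(b), it carries $\liep/\lieq$ to $\xi_x$ for almost every $g$, hence for every $g$. Replacing $g$ by $hg$ with $h\in Q$ shows that $\liep$ is $\mathrm{Ad}(Q)$-invariant. So $\xi$ is the pullback of the $G$-invariant hyperplane field on $G/Q$ defined by $\liep$.

The Killing-orthogonal of $\liep$ is $\lieg^{-\psi_0}$. This line is normalized by $Q$, so $-\psi_0$ is the highest root $\theta$ for any choice of positive roots in $\Sigma_\mu$, and $Q\subset Q_\theta$. The hyperplane field on $G/Q$ is therefore pulled back from the standard contact structure on $G/Q_\theta$. Since it is itself contact, $G/Q\to G/Q_\theta$ has discrete fibers, and so $Q=Q_\theta$. This proves Theorem \ref{thm:class}.\qed

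\section{Proof of Proposition \ref{prop:exp}}

\subsection{Closed sets of roots with small complement}
Write $c=c(\Sigma)$. Given simple roots $\alpha_1,\dots,\alpha_\ell$, let $P_j$ be the set of roots in which $\alpha_j$ has nonnegative coefficient. Let $\Sigma_j=P_j\cap-P_j$, let $W_j$ be its Weyl group, and let $n_j=|\Sigma\sm P_j|$. The numbers $n_j$ are listed in Appendix \ref{app}, from which we read off two facts.
\begin{itemize}
\item If $n_j\le c-2$, then $(\Sigma,j)$ appears in Table \ref{table}. In these cases $\Sigma_j$ is irreducible of rank at least $2$, and $n_j+v(\Sigma_j)\ge c$.
\item If $n_j=c-1$, then $W_j$ fixes no root.
\end{itemize}
Root strings are unbroken, so a closed set containing $\pm\beta$ is invariant under the reflection in $\beta$.

\begin{lemma}\label{lem:roots}
Let $\Delta\subsetneq\Sigma$ be closed, with $|\Sigma\sm\Delta|\le c$. For a suitable choice of simple roots, one of the following holds.
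\begin{enumerate}
\item[(i)] $\Delta$ is parabolic and $|\Sigma\sm\Delta|=c$.
\item[(ii)] $\Delta=P_j$ and $n_j=c-1$.
\item[(iii)] $\Sigma_j\subset\Delta\subset P_j$ for a pair $(\Sigma,j)$ in Table \ref{table}.
\item[(iv)] $\Sigma=B_\ell$ with $\ell\ge3$, and $\Delta$ is the set of long roots.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $\Delta=-\Delta$. If $\Delta$ omits a long root, we may take that root to be $\theta$. The other $c-1$ roots having positive inner product with $\theta$ form pairs $\{\beta,\theta-\beta\}$, and $\Delta$ omits a member of each pair. By symmetry it omits at least $c+1$ roots, a contradiction. So $\Delta$ contains all long roots, and $\Sigma$ is not simply laced.

In type $C_\ell$, the set $\Delta$ is then a product of systems of type $C$ and omits at least $4(\ell-1)>c$ roots. In type $F_4$, the short roots form three orbits of size $8$ under the long reflections, any two of which generate the third, so $\Delta$ omits at least $16>c$ roots. In types $G_2$ and $B_\ell$, the short roots form a single such orbit, so $\Delta$ omits all of them. For $G_2$ there are $6>c$ of these, and for $B_\ell$ we are in case (iv).

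Now suppose $\Delta^u=\{\beta\in\Delta:-\beta\notin\Delta\}$ is nonempty, and let $\eta$ be the sum of its elements. If $\beta\in\Delta$ and $\beta'\in\Delta^u$, and $\beta+\beta'$ is a root, then $\beta+\beta'\in\Delta^u$. Summing along $\beta$-strings gives $(\eta,\beta)\ge0$ for all $\beta\in\Delta$, with strict inequality on $\Delta^u$. Choosing simple roots for which $\eta$ is dominant, we get $\Delta\subset P_j$ for some $j$.

The argument so far applies to any reduced irreducible system $\Sigma'$ of rank at least $2$. It shows that a proper closed subset of $\Sigma'$ omits at least $v(\Sigma')$ roots, and that it is parabolic if it omits exactly that many.

Assume $n_j\le c-2$ and that (iii) fails. Then $\Delta\cap\Sigma_j$ is proper in $\Sigma_j$, so
\[
c\ge|\Sigma\sm\Delta|\ge n_j+v(\Sigma_j)\ge c .
\]
Equality implies that $\Delta$ contains $P_j\sm\Sigma_j$ and that $\Delta\cap\Sigma_j$ is parabolic in $\Sigma_j$. This is case (i).

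Finally assume $n_j\ge c-1$. If $\Delta=P_j$, we are in case (i) or (ii). Otherwise $n_j=c-1$ and $\Delta=P_j\sm\{\beta\}$ for some $\beta\in P_j$. If $\beta\notin\Sigma_j$, then $W_j$ preserves $\Delta$ and so fixes $\beta$, which is impossible. Hence $\beta\in\Sigma_j$ and $-\beta\in\Delta$, and we are in case (i).
\end{proof}

\subsection{Weights of symplectic representations}
In types $B_k$ and $D_k$ we use the usual coordinates $e_1,\dots,e_k$.

\begin{lemma}\label{lem:symp}
Let $S$ be a simply connected split simple group with a representation on a real symplectic vector space $(V,\omega)$.
\begin{enumerate}
\item[(a)] If $S=G$ and the representation is nontrivial, then $\dim V\ge c+1$.
\item[(b)] Suppose $S$ has type $B_k$, $k\ge2$, or $D_k$, $k\ge3$. If $te_1$ is a weight for some $t\ne0$, then $\dim V\ge4k$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The moment map $V\to\lieg^*$, which sends $u$ to $Y\mapsto\omega(Yu,u)$, is equivariant and not identically zero. So some orbit in $V$ maps onto a nonzero coadjoint orbit.

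(b) The two copies of $\SL(2,\R)$ attached to the roots $e_1\pm e_2$ commute. Let $w$ be the product of their standard Weyl elements. It maps the weight space $V_{te_1}$ onto $V_{-te_1}$. The weight $te_1$ takes the value $t$ on both coroots, so $t\in\Z$ and $w^2$ acts on $V_{te_1}$ by $(-1)^{2t}=1$. The bilinear form $\omega(u,wu')$ on $V_{te_1}$ is nondegenerate, and it is skew because
\[
\omega(u',wu)=\omega(wu',w^2u)=-\omega(u,wu').
\]
Thus $\dim V_{te_1}\ge2$. By Weyl symmetry the same holds for all $2k$ weights $\pm te_i$.
\end{proof}

\subsection{Completion of the proof}
Suppose $\Sigma_\mu=\Sigma$. Then $\lambda_0=0$ by Claim \ref{claim:sym}, so some exponent of $\xi$ is nonzero. Claim \ref{claim:rep} and Lemma \ref{lem:symp}(a) give $2m\ge c+1$, a contradiction. By \eqref{eq:count}, Lemma \ref{lem:roots} therefore applies to $\Delta=\Sigma_\mu$. We first exclude cases (iii) and (iv).

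In case (iii) we have $-\alpha_j\in\Psi_\mu$, so Theorem \ref{thm:nonres} gives an exponent $\lambda=-t\alpha_j$ with $t>0$. Let $\liea'$ be the span of the coroots of $\Sigma_j$, and let $\varpi\neq0$ be the restriction of $-\alpha_j$ to $\liea'$. Since $W_j\subset W_\mu$, the exponent $\lambda_0$ vanishes on $\liea'$. Hence $\lambda$ is an exponent of $\xi$. By Claim \ref{claim:sym}, every element of $\pm tW_j\varpi$ is the restriction of an exponent of $\xi$.

In the upper part of Table \ref{table}, the orbit $W_j\varpi$ has $n_j$ elements and does not contain $-\varpi$. So $2m\ge2n_j\ge2v(G)>c$, a contradiction. In the lower part, $\Sigma_j$ has type $B_{\ell-1}$ or $D_{\ell-1}$ and $\varpi=e_1$. Claim \ref{claim:rep} and Lemma \ref{lem:symp}(b) give $2m\ge4\ell-4>c$, again a contradiction.

In case (iv), $\Sigma_\mu$ has type $D_\ell$, so $\lambda_0=0$, and a positive multiple of the short root $e_1$ is an exponent of $\xi$. The same two results give $2m\ge4\ell>c$.

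We are thus in case (i) or (ii), and (1) holds. Moreover $c-1\le|\Psi_\mu|\le d\le c$. Both $c$ and $d$ are odd, so $d=c$. Since $\Sigma_\mu$ is parabolic, there is $a\in A$ at which all roots in $\Psi_\mu$ are negative. In particular no two of these roots are proportional.

In case (i), Theorem \ref{thm:nonres} shows that the exponents are positive multiples of the $d$ roots in $\Psi_\mu$, one for each root. This gives (2) and (3).

In case (ii), $W_j$ fixes $\lambda_0$ but fixes no root, so $\lambda_0$ is not a nonzero multiple of a root. Hence the $d-1$ exponents of $\xi$ are positive multiples of the $d-1$ roots in $\Psi_\mu$. By Claim \ref{claim:sym}, $\lambda_0$ is a sum of two of them, so $\lambda_0(a)<0$. Again (2) and (3) follow.\qed

\section{Proof of Proposition \ref{prop:smooth}}

The contact structure plays no role in this section. Write $\Psi=\Psi_\mu$, and let $N$ be the unipotent group with Lie algebra $\bigoplus_{\psi\in\Psi}\lieg^\psi$. After perturbing the element $a$ in (3), we may list the exponents as $\chi_1,\dots,\chi_d$ with
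\[
0>\chi_1(a)>\dots>\chi_d(a).
\]
Conjugation by $a$ contracts $N$. We write points of $G\times M$ as $z=(g,x)$.

\subsection{Atoms and normal forms}
Since all fiberwise exponents of $a$ are negative, the conditional measures of $\mu$ on the fibers have atoms (see \cite{RW} and \cite[Section 5]{BRW1}). By ergodicity, the conditional measure over almost every $g$ is uniform on a set $S(g)\subset M$ of fixed finite cardinality $k$.

Every $b\ne e$ in $A$ acts ergodically on $(X,\mu)$. Indeed, $b$ is ergodic on $G/\Gamma$, so $\mu$ has at most $k$ ergodic components for $b$. The connected group $A$ permutes them transitively, so there is only one.

For $z=(g,x)$, define the stable set
\[
W(z)=\Big\{y\in M:\limsup_{t\to\infty}\tfrac1t\log d_{a^tg}(x,y)<0\Big\}.
\]
For almost every $z$ this set is open, and the upper limit is at most $\chi_1(a)$ on it. Stable sets over a fixed $g$ are equal or disjoint. By \eqref{eq:int}, for almost every $g$ they do not change when $g$ is replaced by $hg$ with $h\in AN$.

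We use the normal form theorem for nonuniform contractions and the maps commuting with them \cite[Section 2]{KS}; see also \cite{Mel}. It requires only that the fiberwise $C^r$ norms be tempered, which holds by Section \ref{sec:susp}. Extending its local charts to the stable sets by the dynamics, we get the following statement.

\begin{theorem}[\cite{KS}]\label{thm:NF}
There are an integer $D$ and a measurable, $\Gamma$-equivariant family of $C^\infty$ diffeomorphisms $H_z\colon\R^d\to W(z)$, with $H_z(0)=x$, whose derivatives at $0$ send the standard basis to unit vectors in the Oseledets lines. For each $b\in A$ and almost every $z$, the map $P_{b,z}=H_{bz}\inv\circ H_z$ and its inverse are polynomial of degree at most $D$, and
\begin{equation}\label{eq:tri}
(P_{b,z}(w))_j=L_j(b,z)\,w_j+p_{j,b,z}(w_1,\dots,w_{j-1}).
\end{equation}
Here $p_{j,b,z}$ has no constant or linear terms, and $\frac1t\log|L_j(b^t,z)|\to\chi_j(b)$.
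\end{theorem}

The form \eqref{eq:tri} holds because a nonlinear sub-resonance term in the $j$th coordinate involves only variables that $a$ contracts more slowly.

\subsection{Continuation of atoms along $N$}

\begin{claim}\label{claim:cont}
There is an integer $D'$ such that the following hold for each $n\in N$ and almost every $z=(g,x)$.
\begin{enumerate}
\item[(a)] The set $S(ng)\cap W(z)$ consists of a single point, denoted $F_z(n)$.
\item[(b)] With $n*z=(ng,F_z(n))$, the map $H_z\inv\circ H_{n*z}$ is polynomial of degree at most $D'$.
\end{enumerate}
\end{claim}

\begin{proof}
By Lusin's theorem, there are compact subsets of $X$ of measure arbitrarily close to $1$ over which $S$ is continuous and $z\mapsto H_z$ is continuous in the $C^\infty$ topology. By the ergodic theorem, for almost every $g$ we can find one such set, and a sequence of times $t\to\infty$, at which this set contains all atoms over $a^tg$ and over $a^tng$. We restrict $t$ to this sequence. Passing to a subsequence, choose $\gamma_t\in\Gamma$ such that $a^tg\gamma_t$ converges. Since $a^tna^{-t}\to e$, the sequence $a^tng\gamma_t$ has the same limit. Hence $\gamma_t\inv S(g)$ and $\gamma_t\inv S(ng)$ converge to the same set of $k$ points.

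Along a further subsequence, exactly one $x'\in S(ng)$ satisfies $d(\gamma_t\inv x,\gamma_t\inv x')\to0$. For the other points of $S(ng)$ the corresponding distance is bounded below, so they are not in $W(z)$. The charts $H_{a^tz\gamma_t}$ lie in a compact family, so their images $\gamma_t\inv W(z)$ contain a ball of fixed radius about $\gamma_t\inv x$. Thus $x'\in W(z)$. This proves (a).

Put $z'=n*z$, so that $W(z')=W(z)$. We have
\begin{equation}\label{eq:trans}
H_z\inv\circ H_{z'}=P_{a^t,z}\inv\circ\Phi_t\circ P_{a^t,z'},\qquad \Phi_t=H_{a^tz}\inv\circ H_{a^tz'} .
\end{equation}
After translation by $\gamma_t$, the two charts defining $\Phi_t$ lie in a compact family and their centers approach each other. So $\Phi_t(0)\to0$, and on a fixed ball about $0$ the maps $\Phi_t$ are bounded in every $C^r$ norm. Fix $0<\kappa<|\chi_1(a)|$. For each $w\in\R^d$ we have $|P_{a^t,z'}(w)|\le e^{-\kappa t}$ for large $t$.

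By \eqref{eq:int} and the ergodic theorem, there is a constant $C$, independent of $z$ and $n$, such that $d_g\le e^{(C-1)t}d_{a^tg}$ for large $t$. Hence $P_{a^t,z}\inv$ maps the ball of radius $e^{-Ct}$ into the unit ball for large $t$. As it has degree at most $D$, its Lipschitz constant on the unit ball is $O(e^{CDt})$.

Choose an integer $r$ with $r\kappa>CD$. Replacing $\Phi_t$ in \eqref{eq:trans} by its Taylor polynomial of degree $r-1$ changes the value at $w$ by $O(e^{(CD-r\kappa)t})$. So $H_z\inv\circ H_{z'}$ is a pointwise limit of polynomial maps of degree at most $D'=rD^2$. This proves (b).
\end{proof}

The function $F_z(n)$ is jointly measurable. Taking $n=e$ shows that distinct atoms over $g$ have disjoint stable sets. So $x\mapsto F_{(g,x)}(n)$ is a bijection from $S(g)$ to $S(ng)$, and $z\mapsto n*z$ preserves $\mu$. Uniqueness in (a) gives, almost everywhere,
\begin{equation}\label{eq:equiv}
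F_{n*z}(n')=F_z(n'n),\qquad F_{bz}(bnb\inv)=F_z(n)\quad(b\in A).
\end{equation}

\subsection{Regularity along root groups}
We repeatedly use the following remark. Let $\rho$ be a measurable map from $X$ to a separable metrizable topological vector space, and let $b\in A$. If $\rho(b^tz)\to0$ for almost every $z$, then $\rho=0$ almost everywhere, because all the maps $\rho\circ b^t$ have the same distribution. We refer to this as \emph{recurrence}.

\begin{claim}\label{claim:root}
Let $\psi\in\Psi$. For almost every $z$, the curve $f_z(s)=H_z\inv F_z(u_\psi(s))$ agrees almost everywhere with a polynomial of degree at most $D^d$. This polynomial vanishes at $0$, and $D_0H_z(f_z'(0))$ spans $E^\psi(z)$.
\end{claim}

\begin{proof}
Let $\chi_i$ be the exponent proportional to $\psi$. Regard the coordinates $f_z^j$ as elements of $L^0(\R)$, with the topology of local convergence in measure. By \eqref{eq:equiv},
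\begin{equation}\label{eq:f}
f_{bz}(e^{\psi(b)}s)=P_{b,z}(f_z(s)).
\end{equation}
For each $j\ne i$, property (2) lets us choose $b_j\in\ker\psi$ with $\chi_j(b_j)<0$.

Let $j<i$, and suppose that the coordinates before the $j$th vanish. By \eqref{eq:tri}, $f^j_{b_j^tz}=L_j(b_j^t,z)f_z^j\to0$, so $f^j_z=0$ by recurrence. By induction, all coordinates before the $i$th vanish. Therefore
\begin{equation}\label{eq:fi}
f^i_{bz}(e^{\psi(b)}s)=L_i(b,z)f_z^i(s)\qquad(b\in A).
\end{equation}
The subspace $\R f_z^i\subset L^0(\R)$ is thus invariant under $\ker\psi$. By ergodicity it equals $\R\varphi$ for a fixed function $\varphi$.

Next we show by induction that for $j\ge i$, the function $f_z^j$ lies in the span $V_j$ of $\varphi,\varphi^2,\dots,\varphi^{D^{j-i}}$. Assume this for the coordinates before the $j$th, where $j>i$. By \eqref{eq:tri} and \eqref{eq:f}, we have $f^j_{b_j^tz}=L_j(b_j^t,z)f_z^j$ modulo $V_j$. Recurrence in the quotient $L^0(\R)/V_j$ gives $f_z^j\in V_j$.

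If $\varphi=0$, then $f_z=0$, so $S(u_\psi(s)g)=S(g)$ for almost every $(s,g)$. Then $\mu$ is $U^\psi$-invariant, contrary to $\psi\in\Psi$. So $\varphi\ne0$. By \eqref{eq:fi}, every positive dilation preserves the line $\R\varphi$. Hence there are constants $\tau$ and $c_\pm$ with $\varphi(s)=c_\pm|s|^\tau$ for $\pm s>0$. Writing $f_z^i=\rho(z)\varphi$, we get
\[
\rho(bz)=e^{-\tau\psi(b)}L_i(b,z)\rho(z).
\]
Since $\rho\neq0$, recurrence forces $\chi_i=\tau\psi$. In particular $\tau>0$.

It follows that $s\mapsto F_z(u_\psi(s))$ agrees almost everywhere with a continuous curve $\zeta_z$ that is smooth away from $0$. By \eqref{eq:equiv}, $\zeta_{u_\psi(1)*z}(s)=\zeta_z(s+1)$. Since $z\mapsto u_\psi(1)*z$ preserves $\mu$, almost every $\zeta_z$ is smooth at $0$ as well. So $\varphi$ is smooth, which means that $\tau$ is a positive integer and $\varphi$ is a multiple of $s^\tau$. Then $\zeta_z$ is an immersion away from $0$, and the same translation argument shows that it is an immersion at $0$. As $f_z$ is a polynomial in $s^\tau$, we conclude that $\tau=1$.

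Finally, differentiating \eqref{eq:f} at $0$ gives $(f_{bz}^j)'(0)=e^{-\psi(b)}L_j(b,z)(f_z^j)'(0)$. Taking $b=b_j$, recurrence shows that $(f_z^j)'(0)=0$ for $j\ne i$.
\end{proof}

\subsection{Joint regularity and completion of the proof}
Polynomials on $N$ are understood in exponential coordinates.

\begin{lemma}\label{lem:poly}
Let $h\colon N\to\R$ be measurable and let $R$ be an integer. Suppose that for every $\psi\in\Psi$ and almost every $n$, the function $s\mapsto h(u_\psi(s)n)$ agrees almost everywhere with a polynomial of degree at most $R$. Then $h$ agrees almost everywhere with a polynomial.
\end{lemma}

\begin{proof}
Order $\Psi=\{\psi_1,\psi_2,\dots\}$ so that each $N_j=U^{\psi_1}\cdots U^{\psi_j}$ is normal in $N$. We show by induction that for almost every $n$, the function $y\mapsto h(yn)$ on $N_j$ agrees almost everywhere with a polynomial whose degree is bounded independently of $n$. The case $j=1$ is the hypothesis.

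Put $u=u_{\psi_{j+1}}$ and consider $h(u(s)yn)$ for $(s,y)\in\R\times N_j$. For almost every $y$, it is polynomial in $s$ of degree at most $R$. For almost every $s$, it is polynomial in $y$ of bounded degree, because
\[
u(s)yn=\big(u(s)yu(s)\inv\big)\,u(s)n
\]
and conjugation is linear in exponential coordinates. Lagrange interpolation in $s$ at $R+1$ generic nodes shows that it is polynomial in $(s,y)$, of bounded degree. Since $(s,y)\mapsto u(s)y$ is a polynomial bijection onto $N_{j+1}$ with polynomial inverse, the induction is complete.
\end{proof}

By \eqref{eq:equiv},
\[
H_z\inv F_z(u_\psi(s)n)=\big(H_z\inv\circ H_{n*z}\big)\big(f_{n*z}(s)\big).
\]
By Claims \ref{claim:cont}(b) and \ref{claim:root}, the right side is polynomial in $s$ of bounded degree. Lemma \ref{lem:poly} now shows that, for almost every $z$, the map $F_z$ agrees almost everywhere with a $C^\infty$ map $N\to W(z)$.

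All of this applies to each ergodic component $t_*\mu$ of $\bar\mu$. Let $\bar S(g)$ be the finite set of atoms of $\bar\mu$ over $g$. The least $d_g$-distance between distinct points of $\bar S(g)$ is a positive measurable function on $G/\Gamma$. By Poincar\'e recurrence, distinct points of $\bar S(g)$ therefore have disjoint stable sets. Since $\bar\mu$ is $Q$-invariant, $\bar S$ agrees almost everywhere with a function on $Q\backslash G$.

For every $g$, the map $n\mapsto Qng$ is a diffeomorphism from $N$ onto an open subset of $Q\backslash G$. For almost every $g$, the graph of $\bar S$ over this open set agrees almost everywhere with the union of the graphs of the smooth maps $F_{(g,x)}$, $x\in\bar S(g)$. These graphs are pairwise disjoint, since the maps take values in disjoint stable sets. As $g$ ranges over a set of full measure, these open sets cover $Q\backslash G$, and by continuity the smooth descriptions agree on overlaps. They therefore define a compact submanifold $Z$ that finitely covers $Q\backslash G$. It is $\Gamma$-invariant because $\bar S$ is equivariant. This proves (a).

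For almost every $g$ and every $x\in\bar S(g)$, the point $\sigma(Qu_\psi(s)g)$ lies in $\bar S(u_\psi(s)g)\cap W(g,x)$ for almost every small $s$. It is therefore equal to $F_{(g,x)}(u_\psi(s))$, and (b) follows from Claim \ref{claim:root}.\qed

\appendix
\section{Codimensions of maximal parabolic subgroups}\label{app}

With Bourbaki's numbering of the simple roots, the numbers $n_j$ are as follows.
\begin{itemize}
\item $A_\ell$: $n_j=j(\ell+1-j)$.
\item $B_\ell$ and $C_\ell$: $n_j=j(4\ell+1-3j)/2$.
\item $D_\ell$: $n_j=j(4\ell-1-3j)/2$ for $j\le\ell-2$, and $n_{\ell-1}=n_\ell=\ell(\ell-1)/2$.
\item $E_6$: $16,21,25,29,25,16$.
\item $E_7$: $33,42,47,53,50,42,27$.
\item $E_8$: $78,92,98,106,104,97,83,57$.
\item $F_4$: $15,20,20,15$.
\item $G_2$: $5,5$.
\end{itemize}

The equality $n_j=c-1$ holds exactly for $A_\ell$ with $j\in\{2,\ell-1\}$, for $B_3$ with $j=3$, and for $B_4$ with $j=4$. The line fixed by $W_j$ is spanned by the $j$th fundamental weight, and in these cases it contains no root.

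Table \ref{table} lists the pairs with $n_j\le c-2$, up to diagram automorphisms (including triality for $D_4$). In its upper part, $\varpi$ is the highest weight of a minuscule representation of dimension $n_j$ that is not self-dual.

\begin{table}[h]
\caption{Maximal parabolic sets with $n_j\le c-2$}\label{table}
\centering
$\begin{array}{|l|c|c|c|c|c|l|}
\hline
\Sigma&j&n_j&c&\Sigma_j&v(\Sigma_j)&\text{representation with highest weight }\varpi\\ \hline
A_\ell,\ \ell\ge3&1&\ell&2\ell-1&A_{\ell-1}&\ell-1&\text{standard}\\
D_5&5&10&13&A_4&4&\text{dual of the exterior square}\\
D_6&6&15&17&A_5&5&\text{dual of the exterior square}\\
E_6&1&16&21&D_5&8&\text{half-spin}\\
E_7&7&27&33&E_6&16&\text{$27$-dimensional}\\ \hline
B_\ell,\ \ell\ge3&1&2\ell-1&4\ell-5&B_{\ell-1}&2\ell-3&\text{vector}\\
D_4&1&6&9&D_3&3&\text{vector}\\
D_\ell,\ \ell\ge5&1&2\ell-2&4\ell-7&D_{\ell-1}&2\ell-4&\text{vector}\\ \hline
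\end{array}$
\end{table}

\end{document}
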